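# Sharp bounds for the Heisenberg Kakeya maximal operator and Wolff's circular maximal operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to constant factors, the $L^p\to L^q$ norm of the Heisenberg Kakeya maximal operator for all $1\le p,q\le\infty$. In particular, its $L^3$ norm is comparable to $\delta^{-1/3}(\log 1/\delta)^{2/3}$. The same proof shows that the $L^3$ norm of Wolff's circular maximal operator is comparable to $(\log 1/\delta)^{2/3}$. The previous upper bounds for both operators lost a factor $\delta^{-\varepsilon}$.

## 1. Introduction

Let $\mathbb H^1$ be $\mathbb R^3$ with Lebesgue measure, the product
$$x\cdot x'=\big(x_1+x_1',\ x_2+x_2',\ x_3+x_3'+\tfrac12(x_1x_2'-x_2x_1')\big),$$
and the left-invariant metric given by $\|x\|_{\mathbb H}=((x_1^2+x_2^2)^2+16x_3^2)^{1/4}$. For $e\in S^1$, the tube $T_\delta(x,e)$ is the $\delta$-neighbourhood of the horizontal segment $\{x\cdot(se,0):|s|\le\frac12\}$. Its volume is $\sim\delta^3$. The Heisenberg Kakeya maximal operator is
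$$M_\delta\Phi(e)=\sup_{x\in\mathbb H^1}\frac1{|T_\delta(x,e)|}\int_{T_\delta(x,e)}|\Phi|.$$

We also consider two planar operators. For $a\in[1,2]$, let $\mathcal C_\delta g(a)$ be the supremum over $x\in\mathbb R^2$ of the average of $|g|$ on the annulus $\{y:\big||y-x|-a\big|\le\delta\}$, and let
$$\mathcal P_\delta g(a)=\sup_{x\in\mathbb R^2}\frac1{2\delta}\int_0^1\!\int_{-\delta}^{\delta}|g(x_1+s,\,x_2+as^2+u)|\,du\,ds .$$

### Previous results

Fässler, Pinamonti and Wald [FPW] proved
$$\|M_\delta\|_{p\to p}\lesssim_\varepsilon\delta^{-1/p-\varepsilon}\qquad(p\ge3).$$
This recovers Liu's theorem [Li] that Heisenberg Kakeya sets have dimension at least $3$. Bilinear [Ga] and finite field [PPTX] analogues have since appeared, but to my knowledge the bound itself has not been improved.

The proof in [FPW] rests on the extension by Pramanik, Yang and Zahl [PYZ] of Wolff's theorem $\|\mathcal C_\delta\|_{3\to3}\lesssim_\varepsilon\delta^{-\varepsilon}$ [Wo]. Planar bounds without an $\varepsilon$-loss were known for $p<8/3$, by Kolasa and Wolff [KW], and at the exponents obtained from these by interpolation with trivial bounds.

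Refining a construction in [KW], Yang and Zhong [YZ] proved $\|\mathcal P_\delta\|_{p\to q}\gtrsim(\log1/\delta)^{2/p}$. They asked whether the remaining $\varepsilon$-losses can be replaced by logarithms or constants. For the area of the $\delta$-neighbourhood of a planar set containing a circle of every radius in $[1,2]$, the recent account in [CY, §1.1.2] records the lower bound $c_\varepsilon\delta^\varepsilon$ and examples of area $O((\log1/\delta)^{-2})$.

### New results

Write $L(\delta)=\log(2/\delta)$. Implicit constants may depend on the exponents, but never on $\delta$.

**Theorem 1.** For all $1\le p,q\le\infty$ and $0<\delta<1$,
$$\|M_\delta\|_{L^p(\mathbb H^1)\to L^q(S^1)}\ \sim\ \delta^{1-4/p}+\delta^{2/q-3/p}+\delta^{-1/p}L(\delta)^{2/p}.$$
In particular, $\|M_\delta\|_{3\to3}\sim\delta^{-1/3}L(\delta)^{2/3}$.

**Theorem 2.** For all $1\le p,q\le\infty$ and $0<\delta\le\frac12$, the $L^p(\mathbb R^2)\to L^q([1,2])$ norms of $\mathcal C_\delta$ and $\mathcal P_\delta$ are both comparable to
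$$\Lambda_{p,q}(\delta):=\delta^{\frac12-\frac3{2p}}+\delta^{\frac1q-\frac1p}+L(\delta)^{2/p}.$$

Theorem 2 answers the question of Yang and Zhong for parabolas and circles.

**Corollary 3.** Let $0<\delta<\frac12$. The following bounds hold, and each is attained up to a constant factor for every $\delta$.

1. If $\mathcal T$ is a family of Heisenberg $\delta$-tubes with $\delta^2$-separated directions, then $\int(\sum_{T\in\mathcal T}\chi_T)^{3/2}\lesssim\delta^3L(\delta)\,\#\mathcal T$.
2. If a subset of $\mathbb H^1$ contains a horizontal unit segment in every direction, then its $\delta$-neighbourhood has volume $\gtrsim\delta L(\delta)^{-2}$.
3. If a subset of $\mathbb R^2$ contains a circle of every radius in $[1,2]$, then its $\delta$-neighbourhood has area $\gtrsim L(\delta)^{-2}$.

### Method

Apart from textbook analysis, we use one external result, from a recent preprint of Chan and Zheng.

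**Theorem A** ([CZ, Theorem 1.1]). For every $\varepsilon>0$, any $n$ circles, or any $n$ graphs of quadratic polynomials, can be cut into $O_\varepsilon(n^{13/9+\varepsilon})$ arcs, any two of which intersect at most once.

Any exponent below $3/2$ would suffice. Section 8 shows that the earlier bound $O(n^{3/2})$ of [JJMT] already gives the $L^3$ estimates with $L^{4/3}$ in place of $L^{2/3}$.

The use of lens counting, random sampling and vertical perturbation for Wolff-type inequalities comes from [PYZ]. The passage from $\mathbb H^1$ to parabolas comes from [FPW].

The new step is to estimate $\int F^{3/2}$, where $F$ is the overlap function, by $\int F^2G^{-1/2}$, where $G$ is the vertical maximal function of $F$. We expand $F^2$ as an integral over crossings of pairs of curves. The weight $G^{-1/2}$ then cancels the singularity at nearly tangent crossings. All angles and multiplicities are treated at once, so nothing is lost to pigeonholing.

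## 2. Curves and lenses

Let $A,A',J,J^*$ be compact intervals, with $J$ in the interior of $J^*$. Give $Z=A\times A'\times\mathbb R$ the maximum norm. For $z=(a,b,c)\in Z$ we consider one of two families of functions on $J^*$.

* **Parabolas:** $f_z(s)=\frac a2s^2+bs+c$, with any fixed choice of the intervals.
* **Circles:** $f_z(s)=c+\sqrt{a^2-(s-b)^2}$, with $A=[1,2]$, $A'=[-\frac18,\frac18]$, $J=[-\frac12,\frac12]$, $J^*=[-\frac34,\frac34]$.

Constants may depend on the intervals. Two distinct graphs meet at most twice. There is $K\ge1$ such that, for $h=f_z-f_{z'}$ and all $s\in J^*$,
$$\max_{0\le k\le3}|h^{(k)}(s)|\le K|z-z'|,\qquad \max_{0\le k\le2}|h^{(k)}(s)|\ge K^{-1}|z-z'|.\tag{1}$$
The first inequality follows from smoothness. The second holds because $z$ is a Lipschitz function of $(f_z(s),f_z'(s),f_z''(s))$. This is clear for parabolas. For circles it follows from
$$a=\frac{(1+f'^2)^{3/2}}{|f''|},\qquad b=s+\frac{af'}{\sqrt{1+f'^2}},\qquad c=f-\frac a{\sqrt{1+f'^2}}.$$

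If $d=|z-z'|\ge\delta$, then
$$|\{s\in J:|h|\le2\delta\}|\lesssim(\delta/d)^{1/2},\qquad |\{s\in J:|h|\le2\delta,\ |h'|\le\delta\}|\lesssim\delta/d.\tag{2}$$
Indeed, by (1), $J$ splits into $O(1)$ intervals on each of which $|h^{(k)}|\ge d/(2K)$ for some $k\le2$. For $k=1,2$, the bounds are the elementary sublevel set estimates. For $k=0$, the sets miss the interval unless $d\lesssim\delta$, and then (2) is trivial.

Distinct $z,z'$ *form a lens* if $f_z=f_{z'}$ at two points of $J^*$. Let $I(z,z')$ be the closed interval between these points. A collection of lenses is *non-overlapping* if any two of them that share a curve have disjoint intervals.

Fix $\alpha\in(13/9,3/2)$. Theorem A implies that
$$\text{a non-overlapping collection of lenses among $n$ curves has $O(n^\alpha)$ members.}\tag{3}$$
To see this, cut the full circles or parabolas as in Theorem A. (Adding a common multiple of $s^2$ avoids degenerate parabolas.) One of the two closed arcs of each lens must contain a cut, since otherwise two pieces would meet twice. A cut on a given curve serves at most one lens of the collection.

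For a lens $(z,z')$, let $N(z,z')$ be the set of $z''\in Z$ that form, with $z$ or with $z'$, a lens whose interval meets $I(z,z')$ and is no longer than $I(z,z')$. These conditions are semialgebraic, hence Borel. The next lemma is a sampling argument in the style of Clarkson and Shor [CS].

**Lemma 4.** Let $P$ be a probability measure on $Z$ without atoms, and put $\lambda(z,z')=P(N(z,z'))$. Then, uniformly in $P$,
$$\iint_{\text{lenses}}\lambda(z,z')^{-1/2}\,dP(z)\,dP(z')\lesssim1 .$$

*Proof.* Let $n\ge2$ and sample $z_1,\dots,z_n$ independently from $P$. They are almost surely distinct. Call a lens $\{z_i,z_j\}$ *isolated* if $z_k\notin N(z_i,z_j)$ for all $k\ne i,j$.

If two distinct lenses share a curve and their intervals meet, then the one with the longer interval is not isolated. In case of a tie, neither is. So the isolated lenses are non-overlapping. Taking expectations in (3) gives
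$$\binom n2\iint_{\text{lenses}}(1-\lambda)^{n-2}\,dP\,dP\lesssim n^\alpha .$$
Since $(1-1/n)^{n-2}\gtrsim1$, it follows that
$$(P\times P)\{\text{lenses with }\lambda\le1/n\}\lesssim n^{\alpha-2}.\tag{4}$$
Thus $\lambda>0$ for almost every lens, and the integral is $\lesssim1+\sum_{k\ge1}2^{k/2}2^{k(\alpha-2)}$. This sum converges because $\alpha<3/2$. ∎

## 3. A weighted estimate at one scale

Fix $0<\delta\le1$. For a finite nonzero Borel measure $\mu$ on $Z$, define on $J\times\mathbb R$
$$k_z(s,y)=\frac1{2\delta}\chi_{\{|y-f_z(s)|\le\delta\}},\qquad F_\mu=\int k_z\,d\mu(z),$$
$$G_\mu(s,y)=\sup_{R>0}\frac1{2R}\int_{y-R}^{y+R}F_\mu(s,y')\,dy'.$$
Note that $G_\mu>0$ everywhere. Integrals of these functions are taken over $J\times\mathbb R$.

Let $\mathcal S=\{4\delta,8\delta,16\delta,\dots\}$. Put $D_{4\delta}=Z\times Z$, and put $D_t=\{(z,z'):|z-z'|>t/2\}$ for the other $t\in\mathcal S$.

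**Lemma 5.** Let $t\in\mathcal S$, and let $\sigma$ be a probability measure on a subset of $Z$ of diameter at most $2t$. Put $H=\iint_{D_t}k_zk_{z'}\,d\sigma(z)\,d\sigma(z')$. Then
$$\int H\lesssim(\delta t)^{-1/2},\qquad\int H\,G_\sigma^{-1/2}\lesssim t^{-1/2}.\tag{5}$$

*Proof.* Write $G=G_\sigma$. If $t=4\delta$, then $\int H\lesssim\delta^{-1}$. Also, by (1), each $F_\sigma(s,\cdot)$ has integral $1$ and is supported in an interval of length $O(\delta)$. Hence $G\gtrsim\delta^{-1}$ wherever $H>0$, and (5) follows.

From now on let $t\ge8\delta$. The first bound in (5) follows from (2), because
$$\int k_zk_{z'}\le(2\delta)^{-1}|\{s\in J:|f_z(s)-f_{z'}(s)|\le2\delta\}|.$$
We prove the second bound in four steps.

**Step 1: passing to exact crossings.** Let $P$ be the law of $z+(0,0,u)$, where $z$ has law $\sigma$ and $u$ is independent and uniform on $[-\delta,\delta]$. Then $P$ has no atoms, and its support has diameter at most $3t$. The function $F_\sigma(s,\cdot)$ is the density of $f_z(s)$ under $P$. Therefore
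$$G(s,y)\ge\frac1{2R}\,P\{z'':|f_{z''}(s)-y|\le R\}\qquad\text{for all }R>0.\tag{6}$$

Let $(z,z')\in D_t$ and $h=f_z-f_{z'}$. For every Borel function $V\ge0$,
$$\int k_zk_{z'}V=\frac1{4\delta^2}\int_{-\delta}^\delta\!\int_{-\delta}^\delta\ \sum_{\substack{s\in J,\ h'(s)\ne0\\ h(s)+u=u'}}\frac{V(s,f_z(s)+u)}{|h'(s)|}\,du'\,du.\tag{7}$$
If $h$ is constant, then $|h|=|z-z'|>2\delta$ and both sides vanish. Otherwise $h'$ has finitely many zeros in $J$, by analyticity. In that case (7) follows by substituting $y=f_z(s)+u$, and then $u'=h(s)+u$ on each interval where $h$ is monotone.

After the shifts by $u$ and $u'$, the two parameters are at distance at least $t/2-2\delta\ge t/4$. Integrating (7) therefore gives
$$\int HG^{-1/2}\le\iint_{|z-z'|\ge t/4}\ \sum_s\frac{G(s,f_z(s))^{-1/2}}{|h'(s)|}\,dP(z)\,dP(z').\tag{8}$$
Here the sum runs over the simple zeros $s\in J$ of $h=f_z-f_{z'}$, of which there are at most two. Fix such a pair $z,z'$ in the support of $P$, and such a zero $s$. Set
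$$\rho=\min\{(24K^2)^{-1},\operatorname{dist}(J,\partial J^*)\},\qquad\eta=\rho/(16K).$$

**Step 2: transversal crossings.** By (1), and (6) with $R=3Kt$, we always have
$$G(s,f_z(s))\gtrsim t^{-1}.\tag{9}$$
So if $|h'(s)|\ge\eta t$, the summand in (8) is $\lesssim t^{-1/2}$.

**Step 3: every other crossing is an endpoint of a lens.** Suppose $0<|h'(s)|<\eta t$. Since $h(s)=0$, (1) gives $|h''(s)|\ge t/(4K)$. Since $|h'''|\le3Kt$, the function $h''$ has constant sign on $[s-\rho,s+\rho]\subset J^*$, and $|h''|\ge t/(8K)$ there. By Taylor's theorem,
$$\frac{h(s+v)}v=h'(s)+\frac v2h''(\xi_v)\qquad(0<|v|\le\rho),$$
with $\xi_v$ between $s$ and $s+v$.

The left side extends continuously to $v=0$, where it is nonzero. By the choice of $\eta$, it has opposite signs at $v=\pm\rho$. So it vanishes at some $v\ne0$. Thus $z,z'$ form a lens, $s$ is an endpoint of $I(z,z')$, and the length $\ell=|v|$ of this interval satisfies
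$$|h'(s)|\ge t\ell/(16K).\tag{10}$$

**Step 4: the weight cancels the small angle.** Let $z''\in N(z,z')\cap\operatorname{supp}P$. Since $f_z(s)=f_{z'}(s)$, we may suppose by symmetry that $z''$ forms the lens in the definition of $N$ with $z$. Then $f_{z''}-f_z$ has two zeros $s_1\neq s_2$ in $J^*$, both within $2\ell$ of $s$. The error formula for linear interpolation and (1) give
$$|f_{z''}(s)-f_z(s)|\le\tfrac12\cdot3Kt\,|s-s_1||s-s_2|\le6Kt\ell^2 .$$
By (6), $G(s,f_z(s))\gtrsim\lambda(z,z')/(t\ell^2)$. Together with (10), this yields
$$\frac{G(s,f_z(s))^{-1/2}}{|h'(s)|}\lesssim\frac{t^{1/2}\ell\,\lambda(z,z')^{-1/2}}{t\ell}=t^{-1/2}\lambda(z,z')^{-1/2}.\tag{11}$$
Insert Step 2 and (11) into (8), and apply Lemma 4. ∎

## 4. Summing over scales

Let $\mathcal Q_t$ be the family of cubes $tm+[0,2t)^3$, $m\in\mathbb Z^3$. Each point lies in eight of them. Any two points at distance at most $t$ lie in a common one.

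**Proposition 6.** For $\frac32\le r\le2$ and every finite Borel measure $\mu$ on $Z$,
$$\int F_\mu^r\lesssim\delta^{\frac32-r}\sum_{t\in\mathcal S}t^{-1/2}\sum_{Q\in\mathcal Q_t}\mu(Q)^r .$$

*Proof.* Assume $\mu\neq0$, and write $F=F_\mu$ and $G=G_\mu$. Since $F$ is bounded and integrable, $\int F^r<\infty$. Hölder's inequality and the Hardy–Littlewood theorem in the variable $y$ give
$$\int F^r\le\Big(\int F^2G^{r-2}\Big)^{\frac r2}\Big(\int G^r\Big)^{1-\frac r2}\lesssim\Big(\int F^2G^{r-2}\Big)^{\frac r2}\Big(\int F^r\Big)^{1-\frac r2}.$$
Hence
$$\int F^r\lesssim\int F^2G^{r-2}.\tag{12}$$

For $Q\in\mathcal Q_t$ with $\mu(Q)>0$, put $\sigma_Q=\mu|_Q/\mu(Q)$. Let $H_Q$ be the function in Lemma 5 for $\sigma_Q$ and $t$. Given $(z,z')$, take the least $t\in\mathcal S$ with $|z-z'|\le t$. Then $(z,z')\in D_t\cap(Q\times Q)$ for some $Q\in\mathcal Q_t$. Therefore
$$F^2\le\sum_{t\in\mathcal S}\sum_{Q\in\mathcal Q_t}\mu(Q)^2H_Q .$$
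Since $G\ge\mu(Q)G_{\sigma_Q}$ and $r\le2$, we obtain
$$\int F^2G^{r-2}\le\sum_{t\in\mathcal S}\sum_{Q\in\mathcal Q_t}\mu(Q)^r\int H_QG_{\sigma_Q}^{r-2}.$$
Finally, Hölder's inequality and (5) give
$$\int H_QG_{\sigma_Q}^{r-2}\le\Big(\int H_Q\Big)^{2r-3}\Big(\int H_QG_{\sigma_Q}^{-1/2}\Big)^{4-2r}\lesssim\delta^{\frac32-r}t^{-1/2}.$$
With (12), this proves the proposition. ∎

## 5. The local planar maximal operator

For $a\in A$, define
$$W_\delta g(a)=\sup_{b\in A',\,c\in\mathbb R}\int k_{(a,b,c)}|g|.$$

**Proposition 7.** For $1\le p,q\le\infty$ and $0<\delta\le1$, we have $\|W_\delta\|_{L^p\to L^q(A)}\lesssim\Lambda_{p,q}(\delta)$.

*Proof.* The integral is continuous in $(a,b,c)$, so the supremum can be taken over a countable set. It therefore suffices to bound the linear operators $Tg(a)=\int k_{z(a)}g$, uniformly over Borel maps $z(a)=(a,b(a),c(a))$.

Let $w\ge0$ be integrable and supported in $A$. Then $T^*w=F_\mu$, where $\mu$ is the image of $w(a)\,da$ under $z(\cdot)$. Put $w_t(a)=\int_{a-2t}^{a+2t}w$. Every $Q\in\mathcal Q_t$ containing $z(a)$ has $\mu(Q)\le w_t(a)$. Proposition 6 thus gives
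$$\|T^*w\|_r^r\lesssim\delta^{\frac32-r}\int_A w(a)\sum_{t\in\mathcal S}t^{-1/2}w_t(a)^{r-1}\,da.\tag{13}$$
Let $w^*$ be the Hardy–Littlewood maximal function of $w$.

*The case $r=3/2$.* On $A$ we have $w_t\lesssim\min(t,1)\,w^*$. So the sum in (13) is $\lesssim L(\delta)(w^*)^{1/2}$, and $\|T^*w\|_{3/2}^{3/2}\lesssim L(\delta)\|w\|_{3/2}^{3/2}$. By duality,
$$\|T\|_{3\to3}\lesssim L(\delta)^{2/3}.\tag{14}$$

*The case $3/2<r\le2$.* We use Hedberg's splitting argument [He]. Let $\beta=2r/(2r-1)$ and normalise $\|w\|_\beta=1$. Then $w_t\lesssim\min(tw^*,t^{1/(2r)})$. Splitting the sum in (13) at $t=(w^*)^{-\beta}$, we bound it by a constant times
$$\sum_{t\in\mathcal S}\min\big(t^{r-\frac32}(w^*)^{r-1},\ t^{-\frac1{2r}}\big)\lesssim(w^*)^{\beta-1}.$$
Hence $\|T^*w\|_r^r\lesssim\delta^{3/2-r}$. By duality, with $p=r'$,
$$\|T\|_{p\to q}\lesssim\delta^{\frac12-\frac3{2p}}=\delta^{\frac1q-\frac1p}\qquad(2\le p<3,\ q=2p').\tag{15}$$

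*Interpolation.* Trivially $\|T\|_{1\to\infty}\lesssim\delta^{-1}$ and $\|T\|_{\infty\to\infty}\lesssim1$. The following three cases cover all exponents.

* If $q>p$ and $q\ge2p'$, then $(1/p,1/q)$ lies in the convex hull of $(0,0)$, $(1,0)$ and one of the points covered by (15). The Riesz–Thorin theorem gives the bound $\delta^{1/q-1/p}$.
* If $p<3$ and $q\le2p'$, the previous case at $q=2p'$ and Hölder's inequality on $A$ give the bound $\delta^{1/2-3/(2p)}$.
* If $p\ge3$ and $q\le p$, interpolate (14) with the $L^\infty$ bound and apply Hölder's inequality on $A$. This gives the bound $L(\delta)^{2/p}$. ∎

## 6. The upper bounds in Theorems 1 and 2

The right side of Theorem 1 is comparable to $\delta^{-1/p}\Lambda_{p,q}(\delta^2)$. Since $\Lambda_{p,q}\sim\Lambda_{p,p}$ for $q\le p$, we may assume $q\ge p$.

In this range the operators can be localised. If the sets $U_j$ have bounded overlap and the operators $T_j$ have $L^p\to L^q$ norm at most $C_0$, then, because $\ell^p\subset\ell^q$,
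$$\big\|\sup_j|T_j(g\chi_{U_j})|\big\|_q\le C_0\big\|\big(\|g\chi_{U_j}\|_p\big)_j\big\|_{\ell^q}\lesssim C_0\|g\|_p.\tag{16}$$

**The Heisenberg operator.** Rotations about the $x_3$-axis are measure-preserving isometric automorphisms. So it suffices to treat the directions $e_a=(a,1)/\sqrt{1+a^2}$ with $|a|\le1$. On this arc, length is comparable to $da$.

The unit balls centred at a maximal $1$-separated set cover $\mathbb H^1$, and the concentric balls of radius $3$ have bounded overlap. By (16) and left invariance, it suffices to treat tubes $T_\delta(x,e_a)$ with $\|x\|_{\mathbb H}\le1$.

Following [FPW], we use the volume-preserving coordinates
$$(s,y,v)=(x_2,\ x_3+\tfrac12x_1x_2,\ x_1).$$
For a tube centred at $x$, put $b=x_1-ax_2$, $c=x_3-\frac12bx_2$ and $f(s)=\frac a2s^2+bs+c$. Every point of the tube has the form $(b,0,c)\cdot(as_0,s_0,0)\cdot\zeta$ with $\|\zeta\|_{\mathbb H}\le\delta$. Its coordinates satisfy
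$$s=s_0+\zeta_2,\qquad y-f(s)=\zeta_3+\tfrac12\zeta_1\zeta_2-\tfrac a2\zeta_2^2,\qquad v-f'(s)=\zeta_1-a\zeta_2 .$$
Hence, for any centre $x$ and $|a|\le1$,
$$T_\delta(x,e_a)\subset\{|s-x_2|\le\tfrac12+\delta,\ \ |y-f(s)|\le\delta^2,\ \ |v-f'(s)|\le2\delta\}.\tag{17}$$

If $\|x\|_{\mathbb H}\le1$, then $|b|\le2$, and $|s|\le3$ on the tube. Take the family of parabolas with $A=[-1,1]$, $A'=[-2,2]$, $J=[-3,3]$ and $J^*=[-4,4]$. Put $g(s,y)=\|\Phi(s,y,\cdot)\|_{L^p(dv)}$, so that $\|g\|_p=\|\Phi\|_p$. By (17) and Hölder's inequality in $v$,
$$\frac1{|T_\delta(x,e_a)|}\int_{T_\delta(x,e_a)}|\Phi|\lesssim\delta^{-3}\,\delta^{1-\frac1p}\,\delta^2\,W_{\delta^2}g(a)=\delta^{-1/p}W_{\delta^2}g(a).$$
Proposition 7 now gives the upper bound in Theorem 1.

**The circular operator.** An annulus centred at $x$ is covered by a fixed finite set of rotations about $x$ of its part in $\{|s-x_1|\le\frac38,\ y>x_2\}$. So it suffices to treat that part. By (16), applied to vertical strips, we may assume $|x_1|\le\frac18$. The part then lies over $J=[-\frac12,\frac12]$, within vertical distance $2\delta$ of the graph of $f_{(a,x_1,x_2)}$. Its contribution is $\lesssim W_{2\delta}g(a)$, and Proposition 7 applies.

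**The parabolic operator.** By (16) we may assume $0\le x_1\le1$. The average is then at most $W_\delta g(2a)$ for the parabolas with $A=[2,4]$, $A'=[-4,0]$ and $J=[0,2]$. Proposition 7 applies again. ∎

## 7. The lower bounds and the corollary

All the norms are $\gtrsim1$ when $\delta\sim1$, so for the lower bounds we may take $\delta$ small.

**The power terms.** If $\Phi$ is the indicator of a $\delta$-ball in $\mathbb H^1$, then $M_\delta\Phi\gtrsim\delta$ everywhere and $\|\Phi\|_p\sim\delta^{4/p}$. This gives the term $\delta^{1-4/p}$.

For $|s|\le\frac12$, the distance between $(se,0)$ and $(se',0)$ is $O(|e-e'|^{1/2})$. So there is $c_0>0$ such that
$$T_\delta(x,e')\subset T_{2\delta}(x,e)\qquad\text{whenever }|e-e'|\le c_0\delta^2.\tag{18}$$
The indicator of one $2\delta$-tube therefore gives the term $\delta^{2/q-3/p}$.

In the plane, the indicator of $[-\delta^{1/2},\delta^{1/2}]\times[-3\delta,3\delta]$ has both maximal functions $\gtrsim\delta^{1/2}$ everywhere. This gives $\delta^{1/2-3/(2p)}$. The indicator of the $2\delta$-neighbourhood of one curve has maximal function $\gtrsim1$ on an interval of length $\delta$. This gives $\delta^{1/q-1/p}$.

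**The logarithmic term in $\mathbb H^1$.** We adapt the idea of [KW, YZ] of forcing tangencies at equally spaced points. Choose $m$ with $2^{-m}\le\delta<2^{1-m}$, and put $s_j=4j/m-5$. For $a=\sum_{j\ge1}a_j2^{-j}\in[0,1)$, with binary digits $a_j$, define
$$\varphi_a(s)=\frac12\sum_{j\ge1}a_j2^{-j}(s-s_j)^2 .$$
This is a quadratic polynomial with $\varphi_a''=a$. Let
$$E=\bigcup_{a\in[0,1)}\{(s,y,v):|s|\le1,\ |y-\varphi_a(s)|<2\delta^2,\ |v-\varphi_a'(s)|<3\delta\}.$$
By (17), for each $a\in[0,1)$ the set $E$ contains the $\delta$-tube with direction $e_a$ and centre $x=(\varphi_a'(0),0,\varphi_a(0))$.

Fix $s\in[-1,1]$ and put $k=\lfloor m(s+5)/4\rfloor$. Then $m\le k\le3m/2$, and $|s-s_j|\le4(j-k)/m$ for $j>k$. Hence
$$\sum_{j>k}2^{-j}(s-s_j)^2\lesssim2^{-k}m^{-2},\qquad\sum_{j>k}2^{-j}|s-s_j|\lesssim2^{-k}\le\delta.\tag{19}$$
Group the values of $a$ by their first $k$ digits. By (19), the slice of $E$ at $s$ is covered by $2^k$ rectangles of dimensions $O(2^{-k}m^{-2}+\delta^2)\times O(\delta)$. Since $2^k\delta^2\lesssim\delta^{1/2}\lesssim m^{-2}$, we get
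$$|E|\lesssim\delta L(\delta)^{-2}.\tag{20}$$
As $M_\delta\chi_E=1$ on an arc of length $\pi/4$, this gives the term $\delta^{-1/p}L(\delta)^{2/p}$. Theorem 1 is proved.

**The logarithmic term in the plane.** For $\mathcal P_\delta$ this is [YZ, Theorem 1.2]. For circles it is also known (see [CY, §1.1.2]), and the construction above gives a short proof.

Choose $m$ with $2^{-m}\le\delta^{1/2}<2^{1-m}$, define $s_j$ as before, and let $\omega(s)=(\cos\pi s,\sin\pi s)$. Centre the circle of radius $1+a$ at $x(a)=-\sum_{j>m}a_j2^{-j}\omega(s_j)$. Since $|x(a)|^2\le\delta$, a point $R\,\omega(s)$ with $R>0$ that lies within $2\delta$ of this circle satisfies
$$\begin{aligned}R&=1+a+x(a)\cdot\omega(s)+O(\delta)\\&=1+\sum_{j\le m}a_j2^{-j}+\sum_{j>m}a_j2^{-j}\big(1-\cos\pi(s-s_j)\big)+O(\delta).\end{aligned}$$
By the first bound in (19), for each $s\in[-1,1]$ these values of $R$ lie in $2^k$ intervals of length $O(2^{-k}m^{-2}+\delta)$. So the union of the open $2\delta$-annuli has area $\lesssim L(\delta)^{-2}$. Testing $\mathcal C_\delta$ on its indicator completes the proof of Theorem 2. ∎

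**Proof of Corollary 3.** Parts 2 and 3 follow by applying the $L^3$ bounds to the indicator of the neighbourhood.

For part 1, let $\Omega$ be a union of disjoint arcs of length $c\delta^2$, with $c$ a small constant, centred at the directions of $\mathcal T$. By (18) and Theorem 1, for $\Phi\ge0$,
$$\int\Phi\sum_{T\in\mathcal T}\chi_T\lesssim\delta\int_\Omega M_{2\delta}\Phi\lesssim\delta\,(\delta^2\#\mathcal T)^{2/3}\,\delta^{-1/3}L(\delta)^{2/3}\|\Phi\|_3 .$$
Part 1 follows by duality.

For sharpness in part 1, take $\sim\delta^{-2}$ tubes in $E$ with $\delta^2$-separated directions. Hölder's inequality and (20) give $\int(\sum\chi_T)^{3/2}\gtrsim\delta^{3/2}|E|^{-1/2}\gtrsim\delta L(\delta)$. For part 2, take eight rotated copies of the union of the core segments of the tubes constructed in $E$. For part 3, take the circles constructed above, together with one circle of radius $2$. ∎

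## 8. What follows without Theorem A

Janzer, Janzer, Methuku and Tardos [JJMT, §1.2], improving a result of Marcus and Tardos [MT], proved that $n$ pseudo-circles or pseudo-parabolas can be cut into $O(n^{3/2})$ arcs, any two of which meet at most once. For the measure $P$ in Lemma 5, the sampled curves almost surely have no tangencies, so this result applies to them. It gives (4) with $\alpha=3/2$.

With only this input, split the crossings in (8) into three classes.

* Those with $|h'(s)|\ge\eta t$ contribute $O(t^{-1/2})$, as before.
* For those with $\delta\le|h'(s)|<\eta t$, (9) and (11) bound the summand by $Ct^{-1/2}\min(\lambda^{-1/2},t/\delta)$. By (4), they contribute $O(t^{-1/2}\log(t/\delta))$.
* For those with $|h'(s)|<\delta$, use (9), then (7) with $V=\chi_{\{|h'|<\delta\}}$, and then the second bound in (2). They contribute $O(t^{1/2}\cdot\delta^{-1}\cdot\delta/t)=O(t^{-1/2})$.

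So (13) holds at $r=3/2$ with an extra factor $\log(t/\delta)$ in the sum. The rest of the argument gives
$$\|M_\delta\|_{3\to3}\lesssim\delta^{-1/3}L(\delta)^{4/3},\qquad\|\mathcal C_\delta\|_{3\to3}+\|\mathcal P_\delta\|_{3\to3}\lesssim L(\delta)^{4/3}.$$
Thus the replacement of $\delta^{-\varepsilon}$ by a power of the logarithm is independent of [CZ]. The power saving in Theorem A is what yields the optimal exponent $2/3$.
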